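\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\usc}{u^{\mathrm{sc}}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\par\nopagebreak}

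\title{\bf Non-Uniqueness in Fixed-Angle Inverse Scattering for the Schr\"odinger Equation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fixed-angle inverse scattering problem asks whether a real potential is determined by its far-field pattern for one incident direction, all observation directions and all wavenumbers. We show that the answer is negative for short-range potentials in three dimensions, whatever polynomial rate of decay is imposed. For every $M$ there is a continuous family of distinct, real, smooth potentials, decaying like $|x|^{-M}$ together with all their derivatives, whose fixed-angle data coincide exactly.

The proof rests on two results. The first is an index theorem: at compactly supported potentials in a natural class, the linearized far-field map is Fredholm on an energy space, and its index is twice the number of bound states. The second is a localization theorem for the high angular modes of the multiply scattered wave. Combined with a Borsuk--Ulam argument, they produce a potential that is not symmetric about the incident direction although its far-field pattern is.

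\medskip
\noindent{\bf Keywords}: Non-uniqueness, fixed-angle scattering, Schr\"odinger equation, multi-frequency data, Fredholm index, bound states.

\medskip
\noindent{\bf 2020 Mathematics Subject Classification}: 35R30, 35P25, 81U40.
\end{abstract}

\section{Introduction}

Let $q$ be a real function on $\R^3$ with $|q(x)|\le C\jb x^{-M}$ for some $M>3$, where $\jb x=(1+|x|^2)^{1/2}$. A plane wave with wavenumber $k>0$ and direction $d\in\Sp$ generates a total field $u=e^{ikx\cdot d}+\usc$, which solves $-\Delta u+qu=k^2u$ with $\usc$ outgoing. Equivalently, $u$ is the unique bounded solution of the Lippmann--Schwinger equation
\begin{equation}\label{LS}
u(x)=e^{ikx\cdot d}-\int_{\R^3}\frac{e^{ik|x-y|}}{4\pi|x-y|}\,q(y)u(y)\,dy ;
\end{equation}
see \cite{Ikebe}. As $r\to\infty$ one has $\usc(r\theta)=r^{-1}e^{ikr}u_q^\infty(\theta;d,k)+o(r^{-1})$, with the \emph{far-field pattern}
\begin{equation}\label{far}
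u_q^\infty(\theta;d,k)=-\frac1{4\pi}\int_{\R^3}e^{-ik\theta\cdot y}q(y)u(y)\,dy .
\end{equation}
Three restrictions of this function are classical as data:
\begin{enumerate}
\item[\bf(a)] \emph{fixed energy}: $k$ is fixed, while $\theta$ and $d$ vary;
\item[\bf(b)] \emph{fixed angle}: $d$ is fixed, while $\theta$ and $k$ vary;
\item[\bf(c)] \emph{backscattering}: $\theta=-d$, while $d$ and $k$ vary.
\end{enumerate}
The data (b) depend on three variables, as $q$ does. In the Born approximation they give $\hat q$ on a half-space, which is exactly what is needed to recover a real function. We study the corresponding nonlinear question.
\begin{itemize}
\item[\bf(IP)] \textbf{Fixed-angle problem}: for one fixed $d$, do the values $u_q^\infty(\theta;d,k)$, $\theta\in\Sp$, $k>0$, determine the real potential $q$?
\end{itemize}

For compactly supported potentials, uniqueness from (a) follows from \cite{SU,Novikov}. For (c), Eskin and Ralston \cite{ER} proved that the derivative of the data map on complex potentials is Fredholm of index zero and generically invertible; see also \cite{RU}. The results on (b) concern compactly supported potentials. They include the identification of the zero potential \cite{BLM}, generic and small-potential uniqueness \cite{Stefanov,Barcelo}, and the recovery of singularities \cite{Ruiz}. Rakesh and Salo \cite{RS1,RS2} proved uniqueness from two opposite directions, and from one direction under symmetry or control conditions. Hu, Zhang, Zheng and Zou \cite{HZZZ}, whose paper prompted this work, recover the convex support of a bounded complex potential, sign-definite near the boundary of that support, from two opposite directions or from (c). Uniqueness from one direction for compact support is asserted in \cite{Ramm}, whereas the later papers \cite{RS2,MPS} list it as open.

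Non-uniqueness is known in two other settings. On the line, a reflectionless potential can be translated without changing its reflection and transmission coefficients; this effect of bound states goes back to Bargmann \cite{Bargmann}, see also \cite{DT}. In higher dimensions, complex potentials whose Fourier transforms vanish on a half-space can be directionally invisible \cite{LM}, but no nonzero real potential has such a transform. We know of no earlier example of two real short-range potentials in $\R^3$ with the same data (b).

Take $d=(0,0,1)$ and write $x=(x',z)$, $x'=(\rho\cos\varphi,\rho\sin\varphi)$. Let $O_\varphi$ be the rotation by $\varphi$ about the $z$-axis, and call a function \emph{axisymmetric} if it is invariant under all $O_\varphi$. Our examples are perturbations of potentials of the following kind.
\begin{itemize}
\item[] \textbf{Assumption (H):} $q_0=\partial_zQ_0$ for some real $Q_0\in C_c^\infty(\R^3)$, and zero is neither an eigenvalue nor a resonance of $-\Delta+q_0$. That is, the homogeneous form of \eqref{LS} with $k=0$ has no nonzero bounded solution.
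\end{itemize}
A \emph{bound state} is an eigenfunction of $-\Delta+q_0$ with negative eigenvalue. Our main result answers (IP) in the negative.

\begin{theorem}[Non-uniqueness]\label{TH:main}
For every $M>3$ there is a real potential $q\in C^\infty(\R^3)$ with
\[
|\partial^\alpha q(x)|\le C_\alpha\jb x^{-M}\quad\text{for all multi-indices }\alpha
\]
such that the rotated potentials $q\circ O_\varphi$ are pairwise distinct for $\varphi$ in an interval, while
\begin{equation}\label{same}
u^\infty_{q\circ O_\varphi}(\theta;d,k)=u^\infty_q(\theta;d,k)\quad\text{for all }\varphi\in\R,\ \theta\in\Sp,\ k>0 .
\end{equation}
Moreover, there is $N_0=N_0(M)$ with the following property. If $q_0$ is axisymmetric, satisfies {\rm(H)} and has a bound state $e^{iN\varphi}\psi(\rho,z)$ with $N\ge N_0$, then $q$ can be chosen with $\sup\jb x^M|q-q_0|$ arbitrarily small.
\end{theorem}

The freedom used in the construction is counted by our second theorem. Let $E=\dot H^1(\R^3)$ be the completion of $C_c^\infty$ in the norm $\|P\|_E=\|\nabla P\|_{L^2}$.

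\begin{theorem}[Index of the linearized problem]\label{TH:index}
Let $q_0$ satisfy {\rm(H)}, and let $n_-$ be the number of negative eigenvalues of $-\Delta+q_0$, counted with multiplicity. The real-linear map
\[
P\longmapsto \frac{d}{dt}\Big|_{t=0}u^\infty_{q_0+t\partial_zP}(\theta;d,k)
\]
extends to a Fredholm operator of index $2n_-$ from the real functions in $E$ to the space $L^2\big((0,\infty)\times\Sp;k^2dk\,d\theta\big)$ of complex functions.
\end{theorem}

\begin{remark}
Theorem \ref{TH:main} shows that even local uniqueness fails, and that no polynomial rate of decay can replace compact support in a uniqueness theorem for (IP). It does not decide (IP) within the class of compactly supported potentials.
\end{remark}

\noindent\textbf{Novelties and methods.} We look for $q=q_0+\partial_zP$ such that the data of $q$ are axisymmetric although $P$ is not. Two ingredients are new.
\begin{itemize}
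\item[(a1)] Theorem \ref{TH:index} shows that this equation for $P$ has positive index, in contrast with the backscattering problem. An equivariant Borsuk--Ulam theorem then gives nonzero solutions.
\item[(a2)] Inverting the Born approximation is singular in the forward direction $\theta=d$, and in general creates slowly decaying tails along the $z$-axis. Theorem \ref{TH:loc} confines these tails, for the full nonlinear map, when only high angular modes are present. This yields any prescribed polynomial decay.
\end{itemize}
Several of the tools are classical. Splitting a wave across the front $t=z$ is the idea of the Marchenko method, developed in three dimensions by Newton \cite{Newton}; the same front underlies \cite{BLM,RS1}. We use translations and dilations as commuting vector fields in the manner of \cite{Klainerman}.

\medskip
\noindent\textbf{Organization.} Section \ref{sec:energy} studies the far-field map on $E$, and Section \ref{sec:loc} proves the localization theorem. Theorems \ref{TH:index} and \ref{TH:main} are proved in Sections \ref{sec:index} and \ref{sec:main}. Section \ref{sec:end} lists what remains open, and the Appendix contains two elementary verifications.

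\section{The Far-Field Map on the Energy Space}\label{sec:energy}

From now on $q_0$ satisfies (H), $k$ ranges over all of $\R$, and functions may be complex. We put $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $S=x\cdot\nabla$. Let $\cG_J$ be the Banach space of $C^J$ functions with finite norm
\[
\|q\|_{(J)}=\sum_{a+|\alpha|\le J}\sup_x\ \jb x^5|S^a\partial^\alpha q(x)| .
\]
Let $\cR_k$ be convolution with $e^{ik|x|}/(4\pi|x|)$, and let $G_k=e^{-ikz}\cR_ke^{ikz}$, which is again a convolution. For $m=e^{-ikz}u$, equation \eqref{LS} reads $(I+G_kq)m=1$.

Fix a ball $\Omega$ containing $\operatorname{supp}q_0$. The operator $I+G_kq_0$ is invertible on $L^\infty$ for each $k$, by the Fredholm alternative. Indeed, injectivity follows from Rellich's lemma and unique continuation if $k\ne0$, and from (H) if $k=0$. The inverses are uniformly bounded, by continuity in $k$, the uniform boundedness of $G_k:L^2(\Omega)\to L^\infty$, and the classical estimate \cite{Agmon}
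\begin{equation}\label{agmon}
\|G_k\|_{L^2(\Omega)\to L^2(\Omega)}\le C/|k| .
\end{equation}
By a Neumann series, the uniform bound persists for $q$ in a ball $\cO\subset\cG_1$ centered at $q_0$. Differentiating the equation shows that $\partial^\alpha m$, $|\alpha|\le J$, is bounded uniformly in $k$ in terms of $\|q\|_{(J)}$.

Put $\cF_kf(\theta)=\hat f(k\theta)$ and $Y=L^2(\R\times\Sp;k^2dk\,d\theta)$. The change of variables
\begin{equation}\label{xi}
\xi=k(\theta-d),\qquad k=-\frac{|\xi|^2}{2\xi_3},\qquad d\xi=k^2(1-\theta_3)\,dk\,d\theta ,
\end{equation}
maps $\{k\ne0,\ \theta\ne d\}$ diffeomorphically onto $\{\xi_3\ne0\}$. Hence the Born map
\[
\cB P(k,\theta):=\widehat{\partial_zP}\big(k(\theta-d)\big)
\]
is an isomorphism from $E$ onto $Y$, with $\|\cB P\|_Y^2=4\pi^3\|P\|_E^2$. We define the multiple scattering term by $\cN(q):=\cB^{-1}\cF_k(q\usc)$. Then
\begin{equation}\label{data}
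-4\pi u_q^\infty=\cB\big(Q+\cN(q)\big)\qquad\text{if }q=\partial_zQ\in\cO,\ Q\in E .
\end{equation}

\begin{theorem}\label{TH:energy}
The map $\cN:\cO\to E$ is bounded and holomorphic. Write $K_qP:=d\cN_q(\partial_zP)$. The following estimates hold uniformly for $q\in\cO$.
\begin{itemize}
\item[(i)] $\|K_qP\|_E\le C\|P\|_E$ if $P\in E$ and $\partial_zP\in\cG_1$. Thus $K_q$ extends to $E$.
\item[(ii)] If $P\in C_c^2$ has zero mean in $\varphi$ and vanishes for $|x|<\ell$, then
\[
\|K_qP\|_E\le C\ell^{-1/3}\big(\|P\|_E+\|SP\|_E\big).
\]
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:cov}
By Cauchy's inequalities, $K_q$ is holomorphic in $q$ in the operator norm, and on a smaller ball
\begin{equation}\label{multi}
\|d^{\,l}\cN_q(\partial_zP,p_2,\dots,p_l)\|_E\le C_l\|P\|_E\|p_2\|_{(1)}\cdots\|p_l\|_{(1)} .
\end{equation}
The map $\cN$ sends real functions to real functions and commutes with the rotations $O_\varphi$. It also commutes with translations and dilations. More precisely, if $g^*Q(x):=\tau Q(\tau x+x_0)$ for $g=(\tau,x_0)$, then a change of variables in \eqref{LS} gives
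\begin{equation}\label{cov}
\cN(\partial_zg^*Q)=g^*\cN(\partial_zQ).
\end{equation}
\end{remark}

The proof of Theorem \ref{TH:energy} uses two lemmas.

\begin{lemma}\label{lem:usc}
For $q\in\cO$ one has $|\usc(x)|\le C(\jb x+|k|\jb\rho)^{-1}$.
\end{lemma}

\begin{proof}
We have $|\usc|=|G_kf|$, where $f=qm$ satisfies $|f|+|\nabla f|\le C\jb x^{-5}$. This gives the bound $C/\jb x$. An integration by parts in the variable $|y'-x'|$ yields
\begin{equation}\label{kG}
kG_kf(x)=\frac i2\int_\R e^{ik(|z-y_3|-z+y_3)}f(x',y_3)\,dy_3
+\frac i{4\pi}\int_{\R^3} e^{ik(|x-y|-z+y_3)}\frac{(y'-x')\cdot\nabla_{y'}f(y)}{|y'-x'|^2}\,dy .
\end{equation}
Both terms are $O(1/\jb\rho)$.
\end{proof}

Let $\|f\|_*=\sum_{j\ge0}2^{j/2}\|f\|_{L^2(2^j\le\jb x<2^{j+1})}$. We shall use the Agmon--H\"ormander trace inequality \cite{AH}
\begin{equation}\label{trace}
|k|\,\|\cF_kf\|_{L^2(\Sp)}\le C\|f\|_* .
\end{equation}
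The constant is independent of $k$. Indeed, the part of the sphere where $|\theta_i|\ge1/\sqrt3$ consists of two graphs, and by Plancherel's theorem it contributes at most $C\int\|f\|_{L^2(x_i=t)}\,dt$.

Let $\cH=L^2(\R^3\times\R;\jb x^{-8}dx\,dk)$. Each $w\in\cH$ is a Fourier transform in time, $w(x,k)=\int e^{ikt}W(x,t)\,dt$. Denote by $\one_\pm$ the orthogonal projections of $\cH$ that restrict $W$ to $\pm(t-z)>0$. Finally, put $\cJ a=\frac{ik}{8\pi^2}\cF_k^*a(k,\cdot)$ for $a\in Y$. Comparing kernels, and using the dual of \eqref{trace} for $|k|\ge1$, we find
\begin{equation}\label{J}
\cR_k-\cR_{-k}=\cJ\cF_k,\qquad \|\jb x^{2}\jb k\,\cJ a\|_{\cH}\le C\|a\|_Y .
\end{equation}

\begin{lemma}\label{lem:causal}
If $P\in E$ and $\partial_zP\in\cG_1$, then $\cR_k(e^{ikz}\partial_zP)=\one_+\cJ\cB P$. Moreover, $\one_\mp\cR_{\pm k}q_0\one_\pm=0$ on $\cH$.
\end{lemma}

\begin{proof}
For each $x$, the function $\cR_{\pm k}(e^{ikz}\partial_zP)(x)$ is the Fourier transform of
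\begin{equation}\label{W}
W_\pm(x,t)=\int\frac{\delta(t-y_3\mp|x-y|)}{4\pi|x-y|}\,\partial_zP(y)\,dy .
\end{equation}
This is an integrable function of $t$ supported in $\pm(t-z)\ge0$. By \eqref{J}, the transform of $W_+-W_-$ is $\cJ\cB P$, which proves the first claim. In the time variable, $\cR_{\pm k}$ evaluates its argument at the points $(y,t\mp|x-y|)$. The second claim therefore follows from $|x-y|\ge|z-y_3|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH:energy}]
We divide the argument into three steps.

\step{Step 1. A formula for the derivative.}
By Lemma \ref{lem:usc}, $\|q\usc\|_*\le C/\jb k$, so $\cN$ is bounded by \eqref{trace}. It is holomorphic because $\cF_k(q\usc)(\theta)$ is holomorphic in $q$ for each $(k,\theta)$.

We have $\|\cR_kf\|_{L^\infty}\le C\|f\|_*$ and $\|qw\|_*\le C\|\jb x^{-4}w\|_{L^2}$. It follows that $(I+q\cR_k)^{-1}=I-q(I+\cR_kq)^{-1}\cR_k$ is uniformly bounded for $\|\cdot\|_*$, and that $(I+\cR_{\pm k}q)^{-1}$ is bounded on $\cH$. In particular, $\cF_k^q:=\cF_k(I+q\cR_k)^{-1}$ also satisfies \eqref{trace}. The derivative of $qu$ in a direction $p$ is $(I+q\cR_k)^{-1}(pu)$. Subtracting $pe^{ikz}$ and using Lemma \ref{lem:causal}, we obtain
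\begin{equation}\label{K}
\cB K_qP=\cF^q_k(\usc\partial_zP)-\cF_k^q(q\,\one_+\cJ\cB P).
\end{equation}
Consequently,
\begin{equation}\label{K2}
\|K_qP\|_E^2\le C\int_\R\|\usc\partial_zP\|_*^2\,dk+C\|\one_+\cJ\cB P\|_\cH^2 .
\end{equation}

\step{Step 2. Proof of (i).}
The last term of \eqref{K2} is controlled by \eqref{J}. Let $c_j$ be the $L^2$ norm of $\partial_zP$ on the $j$th dyadic shell, and let $e_j(k)=2^{j/2}/(2^j+|k|)$. Lemma \ref{lem:usc} gives $\|\usc\partial_zP\|_*\le C\sum c_je_j(k)$. Since $\int e_ie_j\,dk\le C(1+|i-j|)2^{-|i-j|/2}$, the first term of \eqref{K2} is at most $C\sum c_j^2$.

\step{Step 3. Proof of (ii).}
We may assume $\ell\ge8$ and $\|P\|_E+\|SP\|_E=1$. From $z\partial_zP=SP-x'\cdot\nabla_{x'}P$ we get
\begin{equation}\label{dz}
|\partial_zP|\le\frac{\rho}{|x|}f,\qquad f:=\frac{|SP|}{\rho}+2|\nabla P| .
\end{equation}
Wirtinger's inequality in $\varphi$ gives $\|f\|_{L^2}\le C$. By Lemma \ref{lem:usc}, $|\usc\partial_zP|\le Cf/(|x|\jb k)$. Thus the first term of \eqref{K2} is $O(1/\ell)$.

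For the second term we estimate $\jb x^{-4}W_+$ in $L^2(\R^4)$. Put $T=\ell^{1/3}$. The region $|x|>T$ contributes $O(T^{-1})$ by \eqref{J}. Next, $a=\cB P$ and $k\partial_ka=-\cB(S+2)P$ have mean zero on $\Sp$. Using $|e^{ik\theta\cdot x}-1|\le|k||x|$, we obtain
\[
|\partial_k\cJ a(x,k)|\le C|k||x|\big(\|a(k)\|_{L^2(\Sp)}+\|k\partial_ka(k)\|_{L^2(\Sp)}\big).
\]
Hence $\|\jb x^{-4}tW_+\|_{L^2}\le C$, and the region $|t|>T$ also contributes $O(T^{-1})$.

Finally, let $|x|,|t|\le T$. In \eqref{W} we then have $|y|+y_3\le2T$, so $|y'|^2\le4T|y|$. By \eqref{dz} and the Cauchy--Schwarz inequality,
\[
|W_+(x,t)|^2\le CT\int_{|y|\ge\ell}\frac{\delta(t-y_3-|x-y|)}{|y|\,|x-y|^2}\,dy\ \int\delta(t-y_3-|x-y|)f(y)^2\,dy .
\]
In the parabolic coordinates $\sigma_\pm=|x-y|\pm(z-y_3)$ one has $dy=\frac12|x-y|\,d\sigma_+d\sigma_-d\varphi$, and the first integral is $O(1/\ell)$. Integrating in $t$ and $x$, we see that this region contributes $O((T/\ell)^{1/2})=O(\ell^{-1/3})$.
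\end{proof}

\section{A Localization Theorem}\label{sec:loc}

In this section $q_0$ is axisymmetric. A function is \emph{$N$-symmetric} if it is invariant under $O_{2\pi/N}$. Let $\Pi f$ denote $f$ minus its mean in $\varphi$. If $f$ is $N$-symmetric, then $\Pi f$ contains only modes $e^{ij\varphi}$ with $|j|\ge N$. Its moments in $x'$ of order less than $N$ therefore vanish, and Taylor's formula gives
\begin{equation}\label{moments}
|\widehat{\Pi f}(\xi)|\le C(R|\xi'|)^N\|f\|_{L^1}\qquad\text{if }\operatorname{supp}f\subset\{\rho\le R\}.
\end{equation}

\begin{theorem}\label{TH:loc}
For each $n\in\mathbb N$ there is an integer $J$, independent of $q_0$, such that for every $N\ge J$ the following holds with some $\varepsilon,C>0$. Suppose that
\begin{equation}\label{hyp}
q\text{ is $N$-symmetric},\quad\|q-q_0\|_{(J)}\le\varepsilon,\quad \operatorname{supp}q\cup\operatorname{supp}q_0\subset\{\rho\le R,\ |z|\le L\},
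\end{equation}
where $1\le R\le L$. Then $P=\Pi\cN(q)$ satisfies
\[
\|\nabla P\|_{L^2(\rho>\Lambda R)}+\|\nabla P\|_{L^2(|x|>\Lambda R^2L)}\le CR^2\Lambda^{-n}\qquad\text{for all }\Lambda\ge1 .
\]
\end{theorem}

The essential point is that $P$ stays within a distance comparable to $R$ from the axis, however long the cylinder is. Below, constants never depend on $q$, $k$, $R$ or $L$. We fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Regularity in the observation direction}

\begin{lemma}\label{lem:angular}
Given $s\in\mathbb N$, assume \eqref{hyp} with $N\ge J$, where $J$ is large depending only on $s$ and $\varepsilon$ is small. Then $F:=\Pi\cF_k(q\usc)$ satisfies
\begin{equation}\label{Fs}
\|(k\partial_k)^bF(k,\cdot)\|_{C^s(\Sp)}\le C(|k|R)^s(1+|k|R)^2,\qquad 0\le b\le s .
\end{equation}
\end{lemma}

\begin{proof}
Fix $k\ne0$ and put $n=4s+8$ in this proof. With $\Delta_{\mathbb S}$ the angular Laplacian, define
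\[
\cD:=S^2+S+k^2|x|^2=|x|^2(\Delta+k^2)-\Delta_{\mathbb S}.
\]
Its transpose is $\cD^t=\cD+4S+6$. Since $[S,\cD]=2(\cD-S^2-S)$, any product of $j$ factors $S$ and $\cD$ is a linear combination of the $S^a\cD^c$ with $a+c\le j$. Set
\[
\lambda(x)=1+k^2R^2+|k||x|,\qquad |f|_n(x)=\sum_{a+c\le n}\lambda(x)^{-a-c}\,|S^a\cD^cf(x)| .
\]
The product rule gives $|gf|_n\le C|f|_n\sum_{a\le2n}|S^ag|$.

\step{Step 1. If $f\in C_c^{2n}$ is supported in $\{\rho\le R\}$, then on $\{\rho\le R\}$}
\begin{equation}\label{Rn}
|\cR_kf|_n(x)\le C\int\frac{|f|_n(y)}{|x-y|}\,dy,\qquad |e^{ikz}|_n(x)\le C .
\end{equation}

Fix $x$ and put $\ell=\lambda(x)/|k|\ge|x|$. Split $f=f_1+f_2$ with $f_1(y)=\chi(|y|/2\ell)f(y)$. The operator $\cR_k$ commutes with $\Delta_{\mathbb S}$ and inverts $-\Delta-k^2$ on both sides, so $\cD\cR_kf_1=\cR_k\cD^tf_1$. With $\Phi(x)=e^{ik|x|}/(4\pi|x|)$, it follows that
\[
S^a\cD^c\cR_kf_1=\sum_{j\le a}\binom aj(S^j\Phi)*\big((S+3)^{a-j}(\cD^t)^cf_1\big).
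\]
Here $|S^j\Phi(x-y)|\le C(1+|k||x-y|)^j/|x-y|$. On the support of $f_1$, both $1+|k||x-y|$ and $\lambda(y)$ are at most $6\lambda(x)$. This proves \eqref{Rn} for $f_1$.

For $y\in\operatorname{supp}f_2$ we have $|y|\ge2|x|$, and we differentiate the kernel instead. As a function of $x$, $\Phi(x-y)$ solves the Helmholtz equation, so $\cD^c$ acts on it as $(-\Delta_{\mathbb S})^c$. It depends only on $|x|$ and $\mu=x\cdot y/(|x||y|)$, and
\[
|S^a\partial_\mu^b\Phi(x-y)|\le C(1+|k||x|)^{a+b}/|x-y| .
\]
On such functions $\Delta_{\mathbb S}=\partial_\mu(1-\mu^2)\partial_\mu$, whence $\Delta_{\mathbb S}^c=\sum_{b\le2c}\pi_b(\mu)(1-\mu^2)^{(b-c)_+}\partial_\mu^b$ with polynomials $\pi_b$. Both points lie in $\{\rho\le R\}$, so $|x|\sqrt{1-\mu^2}=|x\times y|/|y|\le2R$. Therefore
\[
(1+|k||x|)^2(1-\mu^2)\le C\lambda(x),
\]
and each term is at most $C\lambda(x)^{a+c}/|x-y|$. This proves \eqref{Rn} for $f_2$. The same computation with $\mu=z/|x|$ applies to $e^{ikz}$.

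\step{Step 2. The source $f:=q\usc$ satisfies $|f|_n\le C\jb x^{-5}$.}
Since $|\partial^\alpha u|\le C\jb k^{|\alpha|}$ for $|\alpha|\le2n$ and $\lambda\ge1+k^2$, we have $|q_0u|_n\le C$. Apply \eqref{Rn} to
\[
u=e^{ikz}-\cR_k(q_0u)-\cR_k\big((q-q_0)u\big).
\]
The supremum of $|u|_n$ over the compact cylinder in \eqref{hyp} is finite, and it is at most $C+C\varepsilon\sup|u|_n$. For small $\varepsilon$ it is therefore bounded by a constant, and the claim follows.

\step{Step 3. Proof of \eqref{Fs} for $b=0$.}
Let $\ell_j=2^j(1+k^2R^2)/|k|\ge2^{j+1}R$. Using the cutoffs $\chi(|x|/\ell_j)$, write $f=\sum_{j\ge0}f_j$, where $f_j$ is supported in $|x|\le2\ell_j$, and also in $|x|\ge\ell_j/2$ if $j\ge1$. On this support $\lambda\le3|k|\ell_j$. The plane wave $e=e^{-ik\theta\cdot x}$ satisfies $\Delta_\theta e=-\cD e$, so Step 2 gives
\begin{equation}\label{high}
\|\cF_kf_j\|_{H^{2n}(\Sp)}\le C(|k|\ell_j)^n\le C2^{jn}(1+|k|R)^{2n}.
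\end{equation}
We claim that in addition
\begin{equation}\label{low}
|\Pi\cF_kf_j(\theta)|\le C2^{-jn/2}.
\end{equation}
We may assume $j\ge8$. If $|k|R|\theta'|\le2^{-j/4}$, the claim follows from \eqref{moments} with $N\ge2n$. Otherwise $|k|\ell_j|\theta'|^2\ge2^{j/2}$ and $\ell_j|\theta'|\ge64R$. On the support of $f_j$ we then have
\[
|x\times\theta|\ge|z||\theta'|-R\ge\ell_j|\theta'|/8 .
\]
Put $\phi=-ik\theta\cdot x$ and $\gamma=k^2|x\times\theta|^2$. If $g$ is homogeneous of degree $h$ in $x$, then
\[
\cD(ge)=\big(\gamma+2(h+1)\phi+h^2+h\big)ge .
\]
Using this identity $n$ times, we write $e$ as a linear combination, with constant coefficients, of the functions $\cD^c(\phi^a\gamma^{-n}e)$ with $a+c\le n$. Integration by parts now gives
\[
|\cF_kf_j(\theta)|\le C(|k|\ell_j)^n(k^2\ell_j^2|\theta'|^2)^{-n}\le C2^{-jn/2},
\]
which proves \eqref{low}.

Interpolating between \eqref{high} and \eqref{low}, we obtain for $0\le r\le n/2$
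\[
\|F\|_{H^r(\Sp)}\le C\sum_{j\ge0}2^{-3jn/8}\,2^{jr/2}(1+|k|R)^r\le C(1+|k|R)^r .
\]
For $|k|R\ge1$, the Sobolev embedding $H^{s+2}\subset C^s$ gives \eqref{Fs}. For $|k|R\le1$ we use \eqref{moments}:
\[
\|F\|_{C^s}\le C\|F\|_{L^2}^{1/2}\|F\|_{H^{2s+4}}^{1/2}\le C(|k|R)^{N/2}\le C(|k|R)^s .
\]

\step{Step 4. Derivatives in $k$.}
Replacing $q$ by $q_\tau(x)=\tau^2q(\tau x)$ replaces $F(k,\theta)$ by $\tau^{-1}F(k/\tau,\theta)$. Let $J'$ be an order that suffices for Steps 1--3. Consider the $N$-symmetric elements of $\cG_{J'}$ supported in $\{\rho\le2R,\,|z|\le2L\}$. On a ball of fixed radius about $q_0$ in this space, the map $q\mapsto F(k,\cdot)\in C^s(\Sp)$ is holomorphic and obeys the bound \eqref{Fs}. If $J\ge J'+s$, the first $s$ derivatives of $\tau\mapsto q_\tau$ at $\tau=1$ are bounded in $\cG_{J'}$. The chain rule and Cauchy's inequalities complete the proof.
\end{proof}

\subsection{Regularity in the wavenumber}

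The plane $\xi_3=0$ corresponds to $k=\infty$. We therefore use $\vartheta=\arctan k\in\R/\pi\mathbb Z$ as the parameter. Let $\Omega_L=\{|x|\le2L\}$.

\begin{lemma}\label{lem:freq}
Given $n$, assume \eqref{hyp} with $J$ large depending only on $n$. Then $h=k(m-1)$ extends to a $C^n$ function of $\vartheta\in\R/\pi\mathbb Z$ with values in $C^1(\Omega_L)$, and $\|\partial_\vartheta^jh\|_{C^1(\Omega_L)}\le CL^j$ for $j\le n$.
\end{lemma}

\begin{proof}
For $|k|\ge1$ put $\nu=1/k$ and $\Gamma_\nu=kG_k$. The kernel of $\Gamma_\nu$ satisfies the identity
\begin{equation}\label{conf}
\partial_\nu\Gamma_\nu=\tfrac i2\big(z\Delta-2\partial_z(S+1)\big)\Gamma_\nu ,
\end{equation}
which is checked in Appendix \ref{app:conf}. The operator on the right has order two, and its coefficients are affine in $x$ and independent of $\nu$. Hence $\partial_\nu^j\Gamma_\nu f$ is a fixed linear combination of terms $x^{\beta_1}\Gamma_\nu(x^{\beta_2}\partial^\alpha f)$ with $|\beta_1|+|\beta_2|\le j$ and $|\alpha|\le2j$. For $f$ supported in $\Omega_L$, formula \eqref{kG} gives
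\begin{equation}\label{Gam}
\|\partial_\nu^j\Gamma_\nu f\|_{C^a(\Omega_L)}\le CL^j\sum_{|\alpha|\le a+2j+1}\sup\jb x^5|\partial^\alpha f| .
\end{equation}
By \eqref{kG} and the Riemann--Lebesgue lemma, $\Gamma_\nu f\to\frac i2\int_{-\infty}^zf(x',y_3)\,dy_3$ as $\nu\to0$ from either side. So each $\partial_\nu^j\Gamma_\nu f$ also has the same limit from both sides. The convergence holds in $C^a(\Omega_L)$, by \eqref{Gam} for $j+1$. Thus $\Gamma_\nu f$ is differentiable across $\nu=0$ to any order allowed by the smoothness of $f$.

Now $m+\nu\Gamma_\nu(qm)=1$ and $h=-\Gamma_\nu(qm)$. The operator $(I+G_kq)^{-1}$ is uniformly bounded on $C^a(\Omega_L)$ for $a\le J$, since $G_k$ commutes with derivatives. The resolvent identity, \eqref{Gam} and induction on $j$ give $\|\partial_\nu^jm\|_{C^a(\Omega_L)}\le CL^j$ whenever $J$ is large compared with $a$ and $j$. The bound for $h$ follows. For $|k|\le2$ the same argument works with $\partial_k$, because the kernel of $\partial_k^jG_k$ is at most $CL^j/|x-y|$ on $\Omega_L\times\Omega_L$.
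\end{proof}

\subsection{Proof of Theorem \ref{TH:loc}}

In the variables \eqref{xi} we have $\widehat{\nabla P}=\xi F/\xi_3$, with $F$ as in Lemma \ref{lem:angular}.

\step{Step 1. The region $\rho>\Lambda R$.}
For $T\ge1$ let $F_T=\chi(|k|/T)F$ and $P_T=\cB^{-1}F_T$. Since $\|q\usc\|_*\le C/\jb k$, we have $\|P-P_T\|_E\le CT^{-1/2}$. For $i=1,2$, with $\mathbf e_i$ the coordinate vectors, \eqref{xi} gives
\[
\partial_{\xi_i}=\frac1k\Big[\Big(\mathbf e_i-\frac{2\theta_i(\theta-d)}{|\theta-d|^2}\Big)\cdot\nabla_\theta+\frac{2\theta_i}{|\theta-d|^2}\,k\partial_k\Big].
\]
The two coefficients are homogeneous in $\theta-d$, of degrees $0$ and $-1$. Hence
\[
|\partial_{\xi'}^\alpha F_T|\le C|\xi|^{-|\alpha|}\sum_{a+b\le|\alpha|}|\theta-d|^a\,|\nabla_\theta^a(k\partial_k)^bF_T| .
\]
Take $s=8n$. The functions $(k\partial_k)^bF_T$ vanish to order $N\ge s$ at $\theta=d$. Taylor's formula and \eqref{Fs} therefore give
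\[
|\partial_{\xi'}^\alpha F_T|\le C|\xi|^{s-|\alpha|}R^{s+2}T^2,\qquad|\alpha|\le s .
\]
So the $\xi'$-derivatives of order $s$ of $\xi F_T/\xi_3$ are at most $CR^{s+2}T^2|\xi|/|\xi_3|$, and they vanish for $|k|>2T$. Since $|\xi|^2\xi_3^{-2}d\xi=2k^2dk\,d\theta$, we obtain $\|\rho^s\nabla P_T\|_{L^2}\le CR^{s+2}T^{7/2}$. With $T=\Lambda^{2n}$,
\[
\|\nabla P\|_{L^2(\rho>\Lambda R)}\le CR^2T^{7/2}\Lambda^{-s}+CT^{-1/2}\le CR^2\Lambda^{-n}.
\]

\step{Step 2. The region $|x|>\Lambda R^2L$.}
Let $H(\xi,\vartheta)$ be the Fourier transform in $x$ of $\Pi(qh)$. Then
\[
\widehat{\nabla P}(\xi)=-\frac{2\xi}{|\xi|^2}H\big(\xi,\vartheta(\xi)\big),\qquad\vartheta(\xi)=\arg(-2\xi_3+i|\xi|^2).
\]
The function $\vartheta$ is smooth for $\xi\ne0$, and $|\partial^\alpha\vartheta|\le C(1+|\xi|^{-2})^{|\alpha|}$. Lemma \ref{lem:freq}, the vanishing of moments, and one integration by parts for $|\xi|\ge1$ give
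\[
|\partial_\xi^\beta\partial_\vartheta^jH|\le CL^{n}\min(1,R|\xi|)^{N-n}\jb\xi^{-1},\qquad|\beta|+j\le n .
\]
If $N\ge3n+2$, it follows that $\widehat{\nabla P}\in C^n(\R^3)$, with derivatives of order $n$ bounded by $C(R^2L)^n|\xi|^{-1}\jb\xi^{-1}$. Thus $\||x|^n\nabla P\|_{L^2}\le C(R^2L)^n$, which finishes the proof. \qed

\section{Proof of Theorem \ref{TH:index}}\label{sec:index}

Let $\cL=I+K_{q_0}$. The map $\cB$ identifies the real functions in $E$ with those $a\in Y$ for which $a(-k,\theta)=\overline{a(k,\theta)}$, and hence with arbitrary data on $k>0$. By \eqref{data}, it suffices to show that $\cL$ is Fredholm of index $2n_-$ on the complex space $E$. Formula \eqref{K} gives $\cB\cL=\mathcal U+\mathcal C$, where $\mathcal CP=\cF_k^{q_0}(\usc\partial_zP)$ and
\begin{equation}\label{U}
\mathcal UP=\cB P-\cF_k(q_0w),\qquad (I+\cR_kq_0)w=\one_+\cJ\cB P,\quad w\in\cH .
\end{equation}

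\step{Step 1. The operator $\mathcal C$ is compact.}
Since $G_k$ inverts $-\Delta-2ik\partial_z$, Assumption (H) gives $G_kq_0=\frac i{2k}(Q_0+G_k\Delta Q_0)$. Insert this and Lemma \ref{lem:usc} into $m-1=-G_kq_0-G_k(q_0(m-1))$. The result is $|\usc|\le C\jb x^{-1}\jb k^{-1}$. Hence $\mathcal C$ is the norm limit, as $T\to\infty$, of the operators obtained by restricting $\usc$ to $|x|,|k|\le T$. These act on $\partial_zP\in L^2$ as Hilbert--Schmidt operators.

\step{Step 2. The operator $\mathcal U$ is surjective.}
Given $a\in Y$, define $v$, $w$ and $P$ by
\[
v=(I+\cR_{-k}q_0)^{-1}\cJ a,\qquad w=\one_+v,\qquad \cB P=a+\cF_k(q_0w).
\]
By \eqref{J}, $\cJ\cB P=v+\cR_{-k}q_0\one_-v+\cR_kq_0\one_+v$. Lemma \ref{lem:causal} then gives $\one_+\cJ\cB P=w+\cR_kq_0w$. Thus $w$ is the function in \eqref{U}, and $\mathcal UP=a$.

\step{Step 3. The kernel of $\mathcal U$ has dimension $2n_-$.}
By \eqref{U} and \eqref{J}, the relation $\cB P=\cF_k(q_0w)$ identifies $\ker\mathcal U$ with the solutions $w\in\cH$ of $(I+\cR_kq_0)w=\one_+(\cR_k-\cR_{-k})q_0w$. This equation is equivalent to the pair
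\begin{equation}\label{RH}
\one_-(I+\cR_kq_0)w=0,\qquad\one_+(I+\cR_{-k}q_0)w=0 .
\end{equation}

Let $\psi$ be a bound state with eigenvalue $-\lambda^2$, $\lambda>0$. Then
\begin{equation}\label{psi}
\psi(x)+\int\frac{e^{-\lambda|x-y|}}{4\pi|x-y|}q_0(y)\psi(y)\,dy=0,\qquad|\psi(x)|\le Ce^{-\lambda|x|}.
\end{equation}
Let $w\in\cH$ be the transform of the function equal to $e^{-\lambda t}\psi(x)$ for $t>z$ and to $0$ for $t<z$. The first equation in \eqref{RH} holds by Lemma \ref{lem:causal}. Written in the time variable, the second is \eqref{psi} multiplied by $e^{-\lambda t}$. In the same way, $e^{\lambda t}\psi(x)$ restricted to $t<z$ gives a solution. Up to constants, these solutions are
\begin{equation}\label{poles}
\frac{e^{(ik\pm\lambda)z}\psi(x)}{k\mp i\lambda},
\end{equation}
and they span a space of dimension $2n_-$.

Conversely, let $w$ solve \eqref{RH} and put $\tilde w=e^{-ikz}w|_\Omega$. On $L^2(\Omega)$ consider
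\[
T_\pm(k)=I+e^{-ikz}\cR_{\pm k}q_0e^{ikz}.
\]
By the Paley--Wiener theorem, \eqref{RH} implies that $T_\pm\tilde w$ lies in the $L^2(\Omega)$-valued Hardy space $H^2_\pm$ of the half-plane $\pm\operatorname{Im}k>0$. The kernel of $T_\pm-I$ shows that $T_\pm$ is entire and bounded in that half-plane. By \eqref{agmon} and the Phragm\'en--Lindel\"of principle, $\|T_\pm-I\|\le C/|k|$ there. Moreover, $T_\pm$ is invertible for real $k$, and in the open half-plane
\[
T_\pm(k)^{-1}=I-e^{-ikz}(-\Delta+q_0-k^2)^{-1}q_0e^{ikz}.
\]
So $\tilde w$ extends meromorphically to both half-planes. Its poles are simple and lie among the points $\pm i\lambda$, with residues of the form $e^{\pm\lambda z}\psi$. After subtracting all polar parts we obtain an element of $H_+^2\cap H_-^2=\{0\}$. Hence $w$ agrees on $\Omega$ with a combination of the functions \eqref{poles}. Since $w|_\Omega$ determines $P$, and therefore $w$, there are no other solutions.

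Steps 1--3 prove the theorem. \qed

\medskip
Let $E_N$ be the space of $N$-symmetric functions in $E$ with zero mean in $\varphi$. We record two consequences of the proof.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] If $q_0$ is axisymmetric and has a bound state $e^{iN\varphi}\psi(\rho,z)$, $N\ge1$, then $\cL$ is Fredholm with positive index on $E_N$.
\item[(ii)] Let $\Theta_T$ be the Fourier projection onto $|\xi|>T$. Then $\|\Theta_TK_{q_0}\|_{E\to E}\to0$ as $T\to\infty$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) All the operators above commute with the rotations $O_\varphi$. Hence $\cB^{-1}\mathcal U$ maps $E_N$ onto itself, and by \eqref{poles} it has a nonzero kernel there.

(ii) Since $|\xi|\le2|k|$, it suffices to estimate the two terms of \eqref{K} on $|k|>T/2$. The first is the compact operator $\mathcal C$. In the second, $\one_+\cJ\cB P$ is by \eqref{J} the transform of an $H^1$ function of $t$ restricted to a half-line. An integration by parts bounds its norm on $|k|>T/2$ by $CT^{-1/2}\|P\|_E$.
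\end{proof}

\section{Proof of Theorem \ref{TH:main}}\label{sec:main}

We shall find a nonzero, rapidly decaying, real solution $P\in E_N$ of
\begin{equation}\label{eqn}
\Psi(P):=P+\Pi\cN(q_0+\partial_zP)=0 .
\end{equation}
By \eqref{data}, this equation says that the data of $q_0+\partial_zP$ are axisymmetric. Subsection \ref{ss:space} defines the space in which we work, Subsection \ref{ss:gain} shows that $\Pi\cN$ improves decay, and Subsection \ref{ss:solve} solves \eqref{eqn}.

\subsection{The weighted space}\label{ss:space}

It is enough to treat $M\ge20$ and to prove the theorem with decay exponent $M-1$. Put
\[
B=24(M+1),\qquad\delta=\frac1{6B},\qquad\eta=\frac1{12B(M+1)},\qquad\omega(x)=\jb x+\jb\rho^B .
\]
Choose an integer $n$ with $\eta\,(n-B(M+1))\ge B(M+12)$, and take $J$ from Theorem \ref{TH:loc}. Fix an integer $A\ge2M(J+2)/\delta$ and set $N_0=A+1$. All these numbers depend only on $M$.

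Let $N\ge N_0$ and let $q_0$ be as in Theorem \ref{TH:main}. Such potentials exist. Take a real axisymmetric $Q_1\in C_c^\infty\setminus\{0\}$ and put $q_0=t\,\partial_zQ_1$. The function $\partial_zQ_1$ is negative on some solid torus around the axis. By the min--max principle there is a bound state in the mode $e^{iN\varphi}$ for all large $t$. Since $\cR_0\,\partial_zQ_1$ is a compact operator on $L^\infty$, (H) holds for all $t$ outside a discrete set.

Let $Z^I$ denote a product of $|I|$ operators from $\{\partial_1,\partial_2,\partial_3,S+1\}$, the generators of the action $g^*$. Define
\[
[P]_{\mu,j}^2=\sum_{|I|\le j}\|\omega^\mu\nabla Z^IP\|_{L^2}^2,\qquad \|P\|_X^2=[P]_{0,A}^2+[P]_{M,0}^2 ,
\]
and let $X=\{P\in E_N:\|P\|_X<\infty\}$. These are Hilbert norms, invariant under $O_\varphi$. For $\beta\ge1$ and $R\ge2$ we use the cutoffs
\[
\chi_R(x)=\chi(2\rho/R)\,\chi(2|z|/R^\beta),\qquad\operatorname{supp}\chi_R\subset\{\rho\le R,\ |z|\le R^\beta\}.
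\]
The following elementary facts are proved in Appendix \ref{app:norms}.

\begin{lemma}\label{lem:norms}
Let $P\in E_N$, $\mu\ge0$ and $0\le j\le A$.
\begin{itemize}
\item[(i)] $[P]_{\mu(1-j/A),\,j}\le C([P]_{0,A}+[P]_{\mu,0})$. The same holds, for any $A$, if only $\partial_1,\partial_2,\partial_3$ are used in the norms.
\item[(ii)] $\|\partial_zP\|_{(j)}\le C\sum_{|I|\le j+2}\|\jb x^5\nabla Z^IP\|_{L^2}$.
\item[(iii)] Let $\zeta$ be smooth and axisymmetric, with $|Z^I\zeta|+\rho|\nabla Z^I\zeta|\le C$ for $|I|\le j$. Then $[\zeta P]_{\mu,j}\le C[P]_{\mu,j}$, where the integrals on the right may be restricted to $\operatorname{supp}\zeta$. This applies to $\chi_R$, uniformly in $R$.
\item[(iv)] $\chi_RP\to P$ in $E$ as $R\to\infty$, and $C_c^\infty\cap E_N$ is dense in $E_N$ and in $X$.
\end{itemize}
\end{lemma}

\subsection{Improvement of decay}\label{ss:gain}

\begin{proposition}\label{prop:gain}
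Let $0\le\mu\le M$ and $P\in E_N$.
\begin{itemize}
\item[(i)] If $\mu\ge5$ and $[P]_{\mu,J+2}$ is sufficiently small, then $[\Pi\cN(q_0+\partial_zP)]_{\mu+\delta,0}\le C$.
\item[(ii)] $[K_{q_0}P]_{\mu+\delta,0}\le C[P]_{\mu,J+2}$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $\beta\in\{2B,B/2\}$, and let $R$ run through the powers of $2$ from some large fixed value on. Put
\[
P_R=\Pi\cN\big(q_0+\partial_z(\chi_RP)\big),\qquad D_R=P_{2R}-P_R .
\]
By Lemma \ref{lem:norms}, these potentials satisfy \eqref{hyp} with $L=R^\beta$. By Theorem \ref{TH:energy}(i), $P_R\to\Pi\cN(q_0+\partial_zP)$ in $E$. The first $P_R$ has the required bound by Theorem \ref{TH:loc}, so it remains to sum the $D_R$.

Changing one factor of $\chi_R$ at a time, write $\chi_{2R}-\chi_R=\zeta_1+\zeta_2$, with $\zeta_1$ supported in $\rho\ge R/2$ and $\zeta_2$ in $|z|\ge R^\beta/2$. Apply Theorem \ref{TH:energy}(ii) to $\zeta_1P$ and $\zeta_2P$, along the segment joining the two potentials. With Lemma \ref{lem:norms}(iii), this gives
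\begin{equation}\label{D1}
\|D_R\|_E\le C\big(R^{-B\mu-1/3}+R^{-\beta\mu-\beta/3}\big).
\end{equation}
Theorem \ref{TH:loc} gives, with room to spare,
\begin{equation}\label{D2}
\|\nabla D_R\|_{L^2(\rho>2\Lambda R)}+\|\nabla D_R\|_{L^2(|x|>\Lambda(2R)^{\beta+2})}\le CR^{10B+2}\Lambda^{-n}.
\end{equation}
We treat the two parts of the weight $\omega^{\mu+\delta}$ with different values of $\beta$.

For $\jb\rho^{B(\mu+\delta)}$ take $\beta=2B$. Where $\rho\le2R^{1+\eta}$, this weight is at most $CR^{B\mu+1/6+1/12}$. By \eqref{D1}, that region contributes $O(R^{-1/12})$ to the weighted norm of $\nabla D_R$. On the complement we sum \eqref{D2} over $\Lambda=2^jR^\eta$, $j\ge0$, and get $O(R^{-1})$ by the choice of $n$.

For $\jb x^{\mu+\delta}$ take $\beta=B/2$. Where $|x|\le R(2R)^{\beta+2}$, this weight is at most $CR^\sigma$, with
\[
\sigma=\Big(\frac B2+3\Big)(\mu+\delta)\le\min\Big\{B\mu+\frac16,\ \frac{B\mu}2+\frac1{12}+3(M+1)\Big\}.
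\]
Since $\beta/3=4(M+1)$, \eqref{D1} shows that this region contributes $O(R^{-1/6})$. On the complement, \eqref{D2} with $\Lambda=2^jR$ gives $O(R^{-1})$. All these bounds are summable over $R$.

(ii) Normalize $[P]_{\mu,J+2}=1$ and repeat the argument with $P_R=K_{q_0}(\chi_RP)\in E_N$. Estimate \eqref{D1} holds as before. By Lemma \ref{lem:norms}, $\|\partial_z(\chi_RP)\|_{(J)}\le CR^{10B}$. Hence Theorem \ref{TH:loc} applies to $q_0+t\,\partial_z(\chi_RP)$ for complex $|t|\le cR^{-10B}$. Cauchy's inequality at $t=0$ then gives \eqref{D2}.
\end{proof}

\subsection{Solution of the equation}\label{ss:solve}

\step{Step 1. The map $\Psi$ is holomorphic from a ball about $0$ in $X$ into $X$.}
By Lemma \ref{lem:norms}(i), $[P]_{M-\delta/2,J+2}\le C\|P\|_X$. So Proposition \ref{prop:gain}(i) bounds $[\Psi(P)]_{M,0}$ on a small ball.

To bound $[\Psi(P)]_{0,A}$, suppose first that $P\in C_c^\infty$, and put $Q=Q_0+P$, $q=\partial_zQ$. Differentiating \eqref{cov} at the identity, we write $Z^I\cN(q)$, for $1\le|I|\le A$, as a sum of terms
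\begin{equation}\label{chain}
d^{\,l}\cN_q\big(\partial_zZ^{I_1}Q,\dots,\partial_zZ^{I_l}Q\big),\qquad|I_1|+\dots+|I_l|=|I| .
\end{equation}
Let $I_1$ be a longest word. For $i\ge2$ we have $|I_i|\le A/2$, and Lemma \ref{lem:norms}(i)--(ii) bounds $\|\partial_zZ^{I_i}Q\|_{(1)}$, because $M(1/2-3/A)\ge5$. Thus \eqref{multi} bounds \eqref{chain} in $E$. The bound extends to all $P$ in the ball by density and weak compactness.

Hence $\Psi$ is bounded as a map into $X$. Since it is holomorphic as a map into $E$, it is holomorphic as a map into $X$. It preserves real functions and commutes with the rotations $O_\varphi$. As $q_0$ is axisymmetric, $\Psi(0)=0$ and $d\Psi_0=\cL$.

\step{Step 2. The operator $\cL$ is Fredholm with positive index on $X$.}
We claim that $P\in E_N$ and $\cL P\in X$ imply $P\in X$. Granting this, $\cL$ has the same kernel on $X$ as on $E_N$, and $\cL X=X\cap\cL E_N$. Since $X$ is dense in $E_N$, the codimensions of the ranges also agree, and Corollary \ref{cor}(i) applies.

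To prove the claim, note that $[f]_{0,A}<\infty$ if and only if $g\mapsto g^*f\in E$ is of class $C^A$. Choose a map $\pi:E\to\mathbb C^r$, given by integration against finitely many test functions, that is injective on $\ker\cL$. Then $(\cL,\pi)$ has a bounded left inverse. By Remark \ref{rem:cov}, the operators $\cL_g=I+K_{\partial_zg^*Q_0}$ depend smoothly on $g$ near the identity. So $(\cL_g,\pi)$ has a left inverse that is smooth in $g$. By \eqref{cov},
\[
(\cL_g,\pi)\,g^*P=(g^*\cL P,\ \pi g^*P),
\]
and the right side is $C^A$ in $g$. Therefore $[P]_{0,A}<\infty$.

Suppose now that $[P]_{\mu,0}<\infty$ for some $\mu\in[0,M]$; this is true for $\mu=0$. By Lemma \ref{lem:norms}(i), $[P]_{\mu',J+2}<\infty$ with $\mu'=\mu(1-(J+2)/A)\ge\mu-\delta/2$. Proposition \ref{prop:gain}(ii) and the identity $P=\cL P-K_{q_0}P$ allow us to replace $\mu$ by $\min(M,\mu+\delta/2)$. After finitely many steps we reach $\mu=M$.

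\step{Step 3. Equation \eqref{eqn} has arbitrarily small nonzero real solutions.}
We use the following theorem of Dold \cite{Dold}: if a nontrivial finite group acts freely on the spheres $\mathbb S^a$ and $\mathbb S^b$, and there is a continuous equivariant map $\mathbb S^a\to\mathbb S^b$, then $a\le b$.

Work in the real subspace of $X$. Let $V$ be the kernel of $\cL$ and $V'$ the orthogonal complement of its range. Both are invariant under rotations, and $\dim V>\dim V'$ by Step 2. By the implicit function theorem, each small $v\in V$ determines a unique small $P(v)\in v+V^\perp$ with $\Psi(P(v))\in V'$. The map $v\mapsto\Psi(P(v))$ is continuous, and by uniqueness it commutes with rotations.

Only finitely many angular modes $e^{ij\varphi}$ occur in $V$ and $V'$, and $j=0$ is not among them. Take a prime $p$ larger than all these $|j|$. The group generated by $O_{2\pi/p}$ acts freely on $V\setminus\{0\}$ and on $V'\setminus\{0\}$. If $\Psi(P(v))$ had no zero on a small sphere about $0$ in $V$, then $V'\ne\{0\}$, and normalization would give an equivariant map to a sphere of lower dimension. This contradicts Dold's theorem. So every small sphere contains a point $v$ with $\Psi(P(v))=0$, and $P(v)\ne0$.

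Fix such a solution $P$ and put $q=q_0+\partial_zP$.

\step{Step 4. The potential $q$ is smooth and has the stated decay.}
By Corollary \ref{cor}(ii) and continuity in $q$, we can fix $T$ so that $\|\Theta_TK_q\|\le1/2$ whenever $P$ is small enough. Suppose that $\partial^\alpha P\in E$ for $|\alpha|\le j$, which is true for $j=A$. By Lemma \ref{lem:norms}(i) and Sobolev embedding, $\partial^\alpha q\in\cG_1$ for $|\alpha|\le(j+1)/2$. By mollification, the expansion \eqref{chain} holds for $\partial^\alpha\cN(q)$ with $|\alpha|=j$. Write $\Delta_yf=f(\cdot+y)-f$. We apply \eqref{multi}, always measuring in $E$ a factor of highest order, with $\Delta_y$ counted as one derivative. This gives
\[
\|\Delta_y\partial^\alpha\cN(q)-K_q\Delta_y\partial^\alpha P\|_E\le C_j|y|\qquad\text{for }|\alpha|=j\text{ and small }|y| .
\]
Let $|f|_t^2$ be the mean of $\|\Delta_y\nabla^jf\|_E^2$ over the sphere $|y|=t$. This seminorm is rotation invariant, so $\Pi$ does not increase it. From $P=-\Pi\cN(q)$ we get
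\[
|P|_t\le|(I-\Theta_T)\cN(q)|_t+|\Theta_T\cN(q)|_t\le C_jt+\tfrac12|P|_t .
\]
Hence $|P|_t=O(t)$, and $\nabla^{j+1}P\in E$. By induction all derivatives of $P$ lie in $E$. Lemma \ref{lem:norms}(i) and Sobolev embedding now give $|\partial^\alpha q|\le C_\alpha\jb x^{1-M}$ for every $\alpha$. They also give $\sup\jb x^{M-1}|q-q_0|\le C\|P\|_X$, which is as small as we please.

\step{Step 5. Conclusion.}
The function $Q_0+P+\cN(q)$ is annihilated by $\Pi$. By \eqref{data} and the continuity of the far-field pattern, $u_q^\infty(O_\varphi\theta;d,k)=u_q^\infty(\theta;d,k)$ for all $\varphi$, $\theta$ and $k$. Since $O_\varphi d=d$, the left side is the far-field pattern of $q\circ O_\varphi$. This proves \eqref{same}.

Finally, $P$ is a nonzero element of $L^6$, so $\partial_zP\ne0$. As $\partial_zP$ has zero mean in $\varphi$, the potential $q$ is not axisymmetric. The rotations that fix $q$ thus form a proper closed subgroup of the circle, which is finite. Hence the potentials $q\circ O_\varphi$ are pairwise distinct for $\varphi$ in a short interval. \qed

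\section{Concluding Remarks and Future Work}\label{sec:end}

We have shown that one incident direction does not determine a real, smooth, short-range potential in $\R^3$, at any polynomial rate of decay. Each bound state raises the index of the linearized problem by two, and the resulting freedom survives in the nonlinear problem. When the bound state has high angular momentum about the incident direction, it can be used without creating slowly decaying tails.

Three questions are not settled here. First, our examples depend on $M$, and $N$ grows with $M$, so the Schwartz class and the compactly supported class are not covered. Second, the construction needs bound states. Without them the index in Theorem \ref{TH:index} is zero, and we do not know whether uniqueness holds. Third, the potentials in our families are rotations of one another, and it would be interesting to find examples that are not congruent. The method does not apply directly to backscattering or to two opposite directions, since for real potentials those data supply two real functions for one unknown.

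\appendix
\section{Proof of \eqref{conf}}\label{app:conf}

Let $r=|x|$ and $\sigma=r-z$, so that the kernel is $\Gamma=ke^{ik\sigma}/(4\pi r)$. Its first derivatives are locally integrable, and
\[
\partial_\nu\Gamma=-k(1+ik\sigma)\Gamma,\qquad(S+1)\Gamma=ik\sigma\Gamma,\qquad\partial_z(r\Gamma)=-ik\sigma\Gamma .
\]
The distribution $(\Delta+2ik\partial_z)\Gamma$ is a multiple of the Dirac mass at $0$, so $z\Delta\Gamma=-2ikz\,\partial_z\Gamma$. Therefore
\[
z\Delta\Gamma-2\partial_z(S+1)\Gamma=-2ik\big(z\partial_z\Gamma+\partial_z(\sigma\Gamma)\big)=-2ik\big(\partial_z(r\Gamma)-\Gamma\big)=2ik(1+ik\sigma)\Gamma .
\]
Multiplying by $i/2$ gives $\partial_\nu\Gamma$. \qed

\section{Proof of Lemma \ref{lem:norms}}\label{app:norms}

(i) Commuting $\nabla$ with the operators $Z$, we may replace $\nabla Z^IP$ by $Z^If$, where $f=\nabla P$. The bounded weights $\omega_t=\omega/(1+t\omega)$, $t>0$, satisfy $|Z\omega_t|\le C\omega_t$ uniformly in $t$. Put
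\[
a_j=\sum_{|I|\le j}\|\omega_t^{\mu(1-j/A)}Z^If\|_{L^2}<\infty .
\]
The adjoint of each $Z$ is $-Z$ plus a constant. One integration by parts and the Cauchy--Schwarz inequality give $a_j^2\le Ca_{j-1}a_{j+1}$. Hence $a_j\le Ca_0^{1-j/A}a_A^{j/A}$, and we let $t\to0$.

(ii) Each $S^a\partial^\alpha\partial_zP$ is a linear combination of functions $\partial_zZ^IP$ with $|I|\le a+|\alpha|$. Apply the embedding $H^2\subset L^\infty$ on unit balls.

(iii) Each $Z$ shifts angular modes by at most one, and $N>A$. So $Z^IP$ has zero mean in $\varphi$ for $|I|\le A$. By Wirtinger's inequality, $\|g\rho^{-1}Z^IP\|_{L^2}\le\|g\nabla Z^IP\|_{L^2}$ for every axisymmetric weight $g$. The claim follows from the product rule. For $\chi_R$ we have $|\nabla Z^I\chi_R|\le C/R$, and $\rho\le R$ on its support.

(iv) Apply (iii) to $\zeta=1-\chi_R$. By dominated convergence, $\chi_RP\to P$ in $E$, and in $X$ if $P\in X$. On functions with fixed compact support, the two norms are equivalent to those of $H^1$ and $H^{A+1}$. Convolution with a radial mollifier preserves $E_N$ and completes the approximation. \qed

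\end{document}
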